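\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lemA}[thmA]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\ii}{\mathrm i}
\newcommand{\ud}{\mathrm d}
\newcommand{\db}{\bar\partial}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mult}{mult}

\title{Multiplicities of Neumann and Robin eigenvalues, Vekua's representation, and extremal polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

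\begin{document}
\maketitle

\begin{abstract}
We prove that the largest multiplicity of the $k$-th Neumann eigenvalue of a bounded simply connected Lipschitz domain in the plane is
$\lfloor (1+\sqrt{8k-7})/2\rfloor$, for every $k\ge1$. The previously known bounds that are uniform in the domain grow linearly in $k$. The upper bound also holds for positive Robin eigenvalues, with an arbitrary bounded coefficient. It follows from an energy identity for test functions obtained by dividing the Vekua part of an eigenfunction by powers of a conformal map.

We also construct polygons that attain the bound for every $k$, starting from configurations of logarithmic point charges on a line.

\bigskip
\noindent\textbf{Keywords:} free membrane, eigenvalue multiplicity, Robin boundary condition, Vekua's representation, Schwarz--Christoffel map

\bigskip
\noindent\emph{Mathematics Subject Classification} (2020): Primary: 35P15; Secondary: 35J05, 30G20
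\end{abstract}

\tableofcontents

\section{Introduction}

In dimension two, the multiplicity of a Laplace eigenvalue is bounded in terms of its index and the topology of the underlying surface. This was discovered by Cheng~\cite{Che76} and sharpened by Besson~\cite{Bes80} and Nadirashvili~\cite{Nad87}. Colin de Verdi\`ere~\cite{CdV87} showed that no such bound exists on manifolds of higher dimension. Finding the largest possible multiplicity in a given class of surfaces or domains is a classical problem, surveyed in~\cite{BH}.

In this article, we solve this problem for simply connected free membranes. Throughout, $\Omega\subset\C$ is a bounded simply connected Lipschitz domain. Given a real function $\beta\in L^\infty(\partial\Omega)$, we consider the Robin problem
\begin{align}\label{eq:robin}
-\Delta u=\mu u\quad\text{in }\Omega,\qquad \partial_n u+\beta u=0\quad\text{on }\partial\Omega,
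\end{align}
where $\partial_n$ is the outward normal derivative. The Neumann problem is the case $\beta=0$. We list the eigenvalues with multiplicity as $\mu_1<\mu_2\le\mu_3\le\cdots$, and write $N(\mu)$ for the number of eigenvalues \emph{strictly} below $\mu$. By the min-max principle, $N(\mu)$ is the largest dimension of a subspace of $W^{1,2}(\Omega)$ on which
\begin{align*}
Q_\mu(v):=\int_\Omega\big(|\nabla v|^2-\mu v^2\big)\,\ud A+\int_{\partial\Omega}\beta v^2\,\ud s
\end{align*}
is negative definite.

\subsection*{Reminder: known multiplicity bounds}

For smooth plane domains, Nadirashvili~\cite{Nad87} proved that $\mult(\mu_k)\le 2k-1$ in the Dirichlet and Neumann cases; see~\cite{KKP14} for Robin conditions. For simply connected domains and $k\ge3$, this was improved to $2k-3$ by Hoffmann-Ostenhof, Michor \& Nadirashvili~\cite{HMN99} in the Dirichlet case, and by B\'erard \& Helffer~\cite{BH} for all three boundary conditions. These proofs rest on Courant's nodal domain theorem.

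Recently, Chen, Long \& Zhang~\cite{CLZ1} found the sharp bound when any number of holes is allowed. It equals $k$ for $k\ge3$, and $3$ for $k=2$, again for all three boundary conditions. Simple connectivity is known to matter for $k=2$. The multiplicity is then at most two, by Nadirashvili~\cite{Nad86} for the Neumann problem and by~\cite{CLZ2} for the Dirichlet problem.

On a fixed smooth domain, Weyl's law with sharp remainder gives $\mult(\mu_k)=O(\sqrt k)$, with a constant that depends on the domain. We know of no earlier sublinear bound that is uniform over simply connected free membranes.

\subsection{The maximal multiplicity}

\begin{thm}\label{thm:main}
For every $k\ge1$, the largest multiplicity of the $k$-th Neumann eigenvalue among bounded simply connected Lipschitz domains in the plane is
\begin{align*}
M(k):=\bigg\lfloor\frac{1+\sqrt{8k-7}}{2}\bigg\rfloor .
\end{align*}
\end{thm}

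The sequence $M(k)$ reads $1,2,2,3,3,3,4,4,4,4,\ldots$ and grows like $\sqrt{2k}$. It is smaller than the bound of~\cite{CLZ1} for every $k\ge2$. Theorem~\ref{thm:main} combines the two results below.

\subsection{Vanishing orders at a boundary point}

Fix $a\in\partial\Omega$ and a conformal map $w$ from $\Omega$ onto the upper half-plane $\HH$ with $w(a)=0$. The \emph{order} of an eigenfunction $u$ at $a$ is the largest integer $j$ such that $u=O(|w|^j)$ near $a$.

\begin{thm}\label{thm:upper}
Let $\mu>0$ be an eigenvalue of~\eqref{eq:robin} of multiplicity $m$. The orders at $a$ of its non-zero eigenfunctions are finite and take exactly $m$ values $0\le n_1<\cdots<n_m$. Moreover,
\begin{align*}
\frac{m(m-1)}2\;\le\; n_1+\cdots+n_m\;\le\; N(\mu).
\end{align*}
\end{thm}

When $\beta\ge0$, the hypothesis $\mu>0$ excludes at most the simple eigenvalue $\mu_1$. We make no claim about non-positive eigenvalues for other $\beta$.

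Filtering an eigenspace by the order of vanishing is the first step in the classical proofs as well~\cite{Che76,Bes80,Nad87}. They go on to count the nodal domains of one eigenfunction of high order. We instead use the whole filtration, and obtain $j$ test functions from each eigenfunction of order $j$. Vekua's theory~\cite{Vek67} writes an eigenfunction as $u=2\Re U$, where $U$ is a complex solution of the same equation built from a holomorphic function. We base this representation at $a$ and consider
\begin{align*}
v=2\Re\sum_{j\ge1}w^{-j}\,U_j ,
\end{align*}
where $u_j=2\Re U_j$ has order at least $j$. Proposition~\ref{prop:energy} expresses $Q_\mu(v)$ as minus a sum of squares. The resulting count resembles the Calabi--Barbosa bound for the area of minimal two-spheres~\cite{Bar75}.

\subsection{Extremal polygons}

\begin{thm}\label{thm:sharp}
For every $m\ge2$, there is a simple polygon with a positive Neumann eigenvalue $\mu$ of multiplicity $m$ such that $N(\mu)=m(m-1)/2$.
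\end{thm}

The polygon consists of a core and $m(m+1)/2$ long rectangular arms. We first produce the multiplicity in a finite-dimensional model, and then transfer it to the polygon by the transversality method of Arnold and Colin de Verdi\`ere~\cite{CdV88}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $k=1$ is trivial. Note that $M(k)$ is the largest $m$ with $m(m-1)/2\le k-1$. Since $N(\mu_k)\le k-1$, Theorem~\ref{thm:upper} gives $\mult(\mu_k)\le M(k)$. For $m=M(k)$, we have $m(m-1)/2<k\le m(m+1)/2$, so the eigenvalue in Theorem~\ref{thm:sharp} is $\mu_k$.
\end{proof}

\noindent\textbf{Outline:} Section~\ref{sec:prelim} sets up Vekua's representation at a boundary point. Sections~\ref{sec:upper} and~\ref{sec:sharp} prove Theorems~\ref{thm:upper} and~\ref{thm:sharp}. Appendix~\ref{app} contains a boundary expansion on Lipschitz domains.

\medskip
\noindent\textbf{Conventions:} Results quoted from the literature carry letters, and those proved here carry numbers. Eigenfunctions are real. We write $\partial=\partial_z$ and $\db=\partial_{\bar z}$, and $H^q$ always denotes a Hardy space.

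\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim} and~\ref{sec:upper}, we translate and dilate $\Omega$ so that $a=0$ and $\mu=4$. The equation becomes
\begin{align}\label{eq:helm}
\partial\db u=-u .
\end{align}
We write $V$ for the eigenspace and $Q:=Q_4$.

\subsection{Lipschitz domains and Hardy spaces}

\begin{lemA}\label{lem:lip}
Let $\psi\colon\D\to\Omega$ be a conformal map from the unit disc.
\begin{enumerate}[(i)]
\item\label{it:hardy} $\psi'\in H^q(\D)$ for some $q\in(1,\infty)$.
\item\label{it:paths} There is $C$ such that any $z_0,z_1\in\Omega$ are joined by a path $\gamma\colon[0,\ell]\to\Omega$, parametrized by arclength, with $\ell\le C|z_1-z_0|$ and $\min(s,\ell-s)\le C\dist(\gamma(s),\partial\Omega)$.
\item\label{it:holder} The eigenfunctions of~\eqref{eq:robin} are H\"older continuous on $\overline\Omega$.
\end{enumerate}
\end{lemA}

The first two items hold for every chord-arc domain, see~\cite[Ch.\,5 and 7]{Pom92}. For the third, see~\cite{Nit11}. We fix $q$ as in~\ref{it:hardy} and set $\delta:=1-1/q$.

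We use three standard facts about $H^q$ on the disc and on the half-plane~\cite{Gar07}. First, conjugation is bounded on $L^q$ (M.~Riesz). Second, every $g\in H^q$ is square integrable with respect to area on bounded sets. Third, by Carleson's embedding theorem and H\"older's inequality,
\begin{align}\label{eq:carleson}
\int_\gamma|g|\,\ud s\le C\,\mathrm{length}(\gamma)^{\delta}
\end{align}
for all segments and circular arcs $\gamma$ in the closed disc or half-plane. A \emph{majorant} is a function on $\HH$ that is a finite sum of a non-negative constant and moduli of functions in $H^q(\HH)$. Near $0$, majorants are square integrable and satisfy~\eqref{eq:carleson}.

Let $\mathcal A$ be the space of holomorphic functions $f$ on $\Omega$ with $(f\circ\psi)'\in H^q(\D)$. It contains the function $z$. Every $f\in\mathcal A$ lies in $W^{1,2}(\Omega)\cap C(\overline\Omega)$, is absolutely continuous on $\partial\Omega$, and satisfies $\ud f/\ud w\in H^q(\HH)$.

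\subsection{Vekua's representation}

For $z_0\in\Omega$ and $f$ holomorphic on $\Omega$, we set
\begin{align}\label{eq:vekua}
I_{z_0}f(z):=\int_{z_0}^zf(\zeta)\,\ud\zeta,\qquad
U_{z_0}[f](z):=\sum_{n\ge0}\frac{(\bar z_0-\bar z)^n}{n!}\,I_{z_0}^nf(z).
\end{align}
If $\gamma$ is a path of length $\ell$ from $z_0$ to $z$, then
\begin{align}\label{eq:factorial}
|I^n_{z_0}f(z)|\le\frac{\ell^n}{n!}\sup_\gamma|f| .
\end{align}
Thus the series converges and can be differentiated term by term, which gives
\begin{align}\label{eq:derivatives}
\db U_{z_0}[f]=-U_{z_0}[I_{z_0}f],\qquad
\partial U_{z_0}[f]=f'+\sum_{n\ge1}\frac{(\bar z_0-\bar z)^n}{n!}\,I_{z_0}^{n-1}f .
\end{align}
In particular, $U_{z_0}[f]$ solves~\eqref{eq:helm}. For bounded $f$, all of this also makes sense when $z_0\in\partial\Omega$. We drop the subscript when $z_0=a=0$.

\begin{thmA}[{Vekua~\cite[Ch.\,I]{Vek67}}]\label{thm:vekua}
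Let $u$ be a real solution of~\eqref{eq:helm} in $\Omega$ and let $z_0\in\Omega$. There is a holomorphic function $f$ on $\Omega$ such that $f(z_0)=u(z_0)/2$ and $u=2\Re U_{z_0}[f]$.
\end{thmA}

This is usually stated with the Riemann function $J_0\big(2\sqrt{(z-\zeta)(\bar z-\bar z_0)}\big)$. Expanding $J_0$ in its power series gives~\eqref{eq:vekua}. We need to move the base point to the boundary.

\begin{lem}\label{lem:boundary}
For every $u\in V$, there is $f\in\mathcal A$ such that $f(a)=u(a)/2$ and $u=2\Re U[f]$. The gradient of $r:=u-2\Re f$ is continuous on $\overline\Omega$. Along the positively oriented boundary,
\begin{align}\label{eq:bc}
\Im\ud f=-\tfrac12(\beta u+\partial_nr)\,\ud s,\qquad
\partial u\,\ud z=\tfrac12(\ud u-\ii\beta u\,\ud s).
\end{align}
\end{lem}

\begin{proof}
Let $f_{z_0}$ be given by Theorem~\ref{thm:vekua}. The constants below do not depend on $z_0$. By Lemma~\ref{lem:lip}\ref{it:holder} and interior estimates, $|\nabla u|\le C\dist(\cdot,\partial\Omega)^{\nu-1}$ for some $\nu\in(0,1)$. Along a path $\gamma$ from $z_0$ as in Lemma~\ref{lem:lip}\ref{it:paths}, formulas~\eqref{eq:factorial} and~\eqref{eq:derivatives} give
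\begin{align*}
\big|(f_{z_0}'-\partial u)(\gamma(s))\big|\le C\sup_{\gamma([0,s])}|f_{z_0}| ,
\end{align*}
while $\int_\gamma|\nabla u|\,\ud s\le C$. Gr\"onwall's inequality yields $\sup_\Omega|f_{z_0}|\le C$, and hence $|f'_{z_0}-\partial u|\le C$. By Lemma~\ref{lem:lip}\ref{it:paths} again, the functions $f_{z_0}$ are uniformly H\"older continuous. Along a sequence $z_0\to a$, they converge uniformly on $\overline\Omega$ to a function $f$ with $f(a)=u(a)/2$ and $u=2\Re U[f]$. By~\eqref{eq:derivatives}, $\nabla r$ is continuous on $\overline\Omega$. In particular, $f\in W^{1,2}(\Omega)$.

Since $\Delta r=-4u$, Green's formula for $r$ and the weak form of~\eqref{eq:robin} give
\begin{align*}
\int_\Omega\nabla\Re f\cdot\nabla\chi\,\ud A=-\frac12\int_{\partial\Omega}(\beta u+\partial_nr)\chi\,\ud s,\qquad\chi\in W^{1,2}(\Omega).
\end{align*}
So $\Re f\circ\psi$ solves a Neumann problem in $\D$ with data bounded by $C|\psi'|\in L^q$. The function $\zeta(f\circ\psi)'(\zeta)$ is the Schwarz integral of these data. Riesz's theorem now gives $f\in\mathcal A$ and the first identity in~\eqref{eq:bc}. The second follows from $\partial u\,\ud z=\ud f+\partial r\,\ud z$ and $\Im(\partial r\,\ud z)=\frac12\partial_nr\,\ud s$.
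\end{proof}

We choose such an $f$ for each element of a basis of $V$, and extend this to a real-linear map $u\mapsto f_u$.

\subsection{The vanishing filtration}

Near $a$, we regard all functions as functions of $w\in\overline\HH$. For $j\ge0$, we set
\begin{align*}
V_j:=\{u\in V\;|\;f_u=O(|w|^j)\text{ as }w\to0\},\qquad\text{so that }V_0=V.
\end{align*}
The next lemma is a boundary version of the Hartman--Wintner expansion~\cite{HW53}. It is proved in Appendix~\ref{app}.

\begin{lem}\label{lem:order}
If $u\in V_j$, there are a real number $c$ and a majorant $\kappa$ such that, near $w=0$,
\begin{align*}
f_u=c\,w^j+O(|w|^{j+\delta}),\qquad\Big|\frac{\ud}{\ud w}\big(f_u-c\,w^j\big)\Big|\le|w|^j\kappa .
\end{align*}
If $c=0$, then $u\in V_{j+1}$.
\end{lem}

Since $c$ is a real linear functional on $V_j$, we obtain
\begin{align}\label{eq:codim}
\dim V_j-\dim V_{j+1}\le1 .
\end{align}
By~\eqref{eq:carleson}, the image in $\overline\Omega$ of the segment $[0,w]$ has length $O(|w|^\delta)$. We add $|\ud z/\ud w|$ to $\kappa$. Then~\eqref{eq:factorial} and~\eqref{eq:derivatives} show that $U=U[f_u]$ satisfies
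\begin{align}\label{eq:asymp}
\begin{split}
U&=c\,w^j+O(|w|^{j+\delta}),\\
\partial U\,\ud z&=c\,\ud(w^j)+O(|w|^j\kappa\,|\ud w|),\qquad
\db U\,\ud\bar z=O(|w|^j\kappa\,|\ud w|).
\end{split}
\end{align}
In particular, $V_j$ consists exactly of the eigenfunctions of order at least $j$ at $a$.

\section{The upper bound}\label{sec:upper}

The goal of this section is to embed $\bigoplus_{j\ge1}V_j$ into $W^{1,2}(\Omega)$ as a subspace on which $Q$ is negative definite.

\subsection{A closed one-form}

If $\phi$ and $\tilde\phi$ are complex solutions of~\eqref{eq:helm}, then the classical one-form
\begin{align*}
\omega(\phi,\tilde\phi):=\phi\,\partial\tilde\phi\,\ud z+\tilde\phi\,\db\phi\,\ud\bar z
\end{align*}
is closed. We only use solutions in the linear span of the functions $U[f]$, $f\in\mathcal A$, and their conjugates. For these, \eqref{eq:carleson} and~\eqref{eq:derivatives} show that the primitives of $\omega(\phi,\tilde\phi)$ are continuous on $\overline\Omega$. Let $P(\phi,\tilde\phi)$ be the primitive that vanishes at $a$. It is bilinear in $(\phi,\tilde\phi)$.

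The following formula is the source of the sign in the energy identity.

\begin{lem}\label{lem:gram}
Let $f,g\in\mathcal A$ vanish at $a$, and write $F=U[f]$ and $G=U[g]$. Then
\begin{align*}
P(\bar G,F)-P(F,\bar G)=F\bar G+2\sum_{n\ge1}\db^nF\;\overline{\db^nG}.
\end{align*}
\end{lem}

\begin{proof}
Let $\Gamma:=\sum_{n\ge1}\db^nF\,\overline{\db^nG}$. We have $\db^nF=(-1)^nU[I^nf]$, and similarly for $G$. By~\eqref{eq:factorial}, the series converges uniformly on $\overline\Omega$, vanishes at $a$, and can be differentiated term by term in $\Omega$. Since $\partial\db^n=-\db^{n-1}$ on solutions, the differentiated series telescope:
\begin{align*}
\partial\Gamma=-F\,\partial\bar G,\qquad\db\Gamma=-\bar G\,\db F .
\end{align*}
Hence $P(F,\bar G)=-\Gamma$. Also, $\omega(\bar G,F)+\omega(F,\bar G)=\ud(F\bar G)$, so $P(\bar G,F)=F\bar G+\Gamma$.
\end{proof}

\subsection{The energy identity}

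Fix $J\ge1$ and $u_j\in V_j$ for $1\le j\le J$. We write $f_j:=f_{u_j}$ and $U_j:=U[f_j]$, and let $c_j$ be the coefficient of $w^j$ in Lemma~\ref{lem:order}. With $h_j:=w^{-j}$ and $h_j'=\ud h_j/\ud z$, we define
\begin{align}\label{eq:test}
v:=2\Re\sum_{j=1}^Jh_jU_j,\qquad D:=\sum_{j=1}^Jh_j'\,U_j .
\end{align}
Each $h_j\circ\psi$ is a rational function whose only pole is $\psi^{-1}(a)$, and $h_j$ is real on $\partial\Omega\smallsetminus\{a\}$. By~\eqref{eq:asymp}, $h_jU_j\to c_j$ at $a$, and the gradient of $h_jU_j$ in the coordinate $w$ is $O(|w|^{\delta-1}+\kappa)$. As the Dirichlet integral is conformally invariant, $v\in W^{1,2}(\Omega)\cap C(\overline\Omega)$.

\begin{prop}\label{prop:energy}
We have
\begin{align}\label{eq:energy}
Q(v)=-8\sum_{n\ge1}\int_\Omega|\db^nD|^2\,\ud A-4\pi\int_0^1\Big(\sum_{j=1}^Jj\,c_jx^j\Big)^2\frac{\ud x}x .
\end{align}
\end{prop}

\begin{proof}
Write $v=\sum_\sigma p_\sigma\phi_\sigma$, where $(p_\sigma,\phi_\sigma)$ runs through the $2J$ pairs $(h_j,U_j)$ and $(\bar h_j,\bar U_j)$. We set
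\begin{align*}
X:=\sum_\sigma p_\sigma\,\partial\phi_\sigma,\qquad
Y:=\sum_\sigma p_\sigma\,\db\phi_\sigma,\qquad
\Theta:=vY\,\ud\bar z+\sum_{\sigma,\tau}p_\sigma\,P(\phi_\tau,\phi_\sigma)\,\ud p_\tau ,
\end{align*}
and apply Stokes' formula to the one-form $\Theta$.

\medskip\noindent\textbf{The interior.}
We have $\partial v=X+D$, $\db v=Y+\bar D$, and $\partial Y=\db D-v$. Therefore
\begin{align}\label{eq:int1}
\partial v\,\db v-v^2=\partial(vY)+\big(X\bar D-v\,\db D\big)+|D|^2 .
\end{align}
The definition of $\omega$ gives
\begin{align}\label{eq:int2}
\sum_{\sigma,\tau}p_\sigma\,\omega(\phi_\tau,\phi_\sigma)\wedge\ud p_\tau=\big(X\bar D-v\,\db D\big)\,\ud z\wedge\ud\bar z .
\end{align}
Next, $\ud p_\sigma\wedge\ud p_\tau$ vanishes when both functions are holomorphic or both are antiholomorphic. Since $\db^nD=\sum_jh_j'\,\db^nU_j$, Lemma~\ref{lem:gram} gives
\begin{align}\label{eq:int3}
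\begin{split}
\sum_{\sigma,\tau}P(\phi_\tau,\phi_\sigma)\,\ud p_\sigma\wedge\ud p_\tau
&=\sum_{j,l}h_j'\,\overline{h_l'}\,\big(P(\bar U_l,U_j)-P(U_j,\bar U_l)\big)\,\ud z\wedge\ud\bar z\\
&=\Big(|D|^2+2\sum_{n\ge1}|\db^nD|^2\Big)\,\ud z\wedge\ud\bar z .
\end{split}
\end{align}
Combining~\eqref{eq:int1}--\eqref{eq:int3} with $\ud z\wedge\ud\bar z=-2\ii\,\ud A$, we obtain
\begin{align}\label{eq:dTheta}
\ud\Theta=-\frac\ii2\Big(|\nabla v|^2-4v^2+8\sum_{n\ge1}|\db^nD|^2\Big)\,\ud A .
\end{align}

\medskip\noindent\textbf{The boundary away from $a$.}
Here $h_j$ is real, so $v=\sum_jh_ju_j$ and
\begin{align*}
\Theta=v\sum_jh_j\,\db u_j\,\ud\bar z+\sum_{j,l}h_j\,P(u_l,u_j)\,\ud h_l .
\end{align*}
By~\eqref{eq:bc}, the terms containing $\beta$ cancel in $\omega(u_l,u_j)$, which thus equals $\frac12\ud(u_ju_l)$ along $\partial\Omega$. All $u_j$ vanish at $a$, so $P(u_l,u_j)=\frac12u_ju_l$ on $\partial\Omega$. Using~\eqref{eq:bc} once more, we find
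\begin{align}\label{eq:bdry}
\Theta=\tfrac12v\,\ud v+\tfrac\ii2\beta v^2\,\ud s\qquad\text{along }\partial\Omega\smallsetminus\{a\}.
\end{align}

\medskip\noindent\textbf{The point $a$.}
We integrate~\eqref{eq:asymp} along the segment $[0,w]$ and use~\eqref{eq:carleson}. Up to errors $O(|w|^{j+l+\delta})$, this gives
\begin{align*}
P(U_l,U_j)&=c_jc_l\,\frac j{j+l}\,w^{j+l},& P(\bar U_l,U_j)&=c_jc_l\,w^j\bar w^l,\\
P(\bar U_l,\bar U_j)&=c_jc_l\,\frac l{j+l}\,\bar w^{j+l},& P(U_l,\bar U_j)&=0 .
\end{align*}
Let $\gamma_\varepsilon$ be the semicircle $\{|w|=\varepsilon\}$, oriented clockwise. Up to forms whose integrals over $\gamma_\varepsilon$ are $O(\varepsilon^\delta)$, we have $vY\ud\bar z=2\sum_{j,l}l\,c_jc_l\,\ud\bar w/\bar w$, and so
\begin{align*}
\Theta&=\sum_{j,l}c_jc_l\bigg[\Big(2l-\frac{l^2}{j+l}-l\Big)\frac{\ud\bar w}{\bar w}-\frac{jl}{j+l}\,\frac{\ud w}w\bigg]
=E\,\Big(\frac{\ud\bar w}{\bar w}-\frac{\ud w}w\Big),
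\end{align*}
where
\begin{align*}
E:=\sum_{j,l}\frac{jl\,c_jc_l}{j+l}=\int_0^1\Big(\sum_jj\,c_jx^j\Big)^2\frac{\ud x}x .
\end{align*}
Hence $\int_{\gamma_\varepsilon}\Theta\to2\pi\ii E$ as $\varepsilon\to0$.

\medskip\noindent\textbf{Stokes' formula.}
On $\Omega_\varepsilon:=\{|w|>\varepsilon\}$, the form $\Theta$ is a finite sum of terms $\chi\,\ud g$ and $\chi\,\ud\bar g$, where $\chi\in C(\overline{\Omega_\varepsilon})$, and $g$ belongs to $\mathcal A$ or is one of the $h_j$. We may therefore apply Stokes' formula on $\Omega_\varepsilon\cap\psi(\rho\D)$ and let $\rho\nearrow1$. The boundary integrals converge because functions in $H^q$ converge to their boundary values in $L^q$. The non-negative series in~\eqref{eq:dTheta} is handled by monotone convergence. Taking imaginary parts, using~\eqref{eq:bdry}, and letting $\varepsilon\to0$, we get
\begin{align*}
-\frac12\int_\Omega\Big(|\nabla v|^2-4v^2+8\sum_{n\ge1}|\db^nD|^2\Big)\ud A=\frac12\int_{\partial\Omega}\beta v^2\,\ud s+2\pi E .
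\end{align*}
This is~\eqref{eq:energy}.
\end{proof}

\subsection{Strict negativity}

\begin{lem}\label{lem:strict}
If $\db D\equiv0$, then $u_1=\cdots=u_J=0$.
\end{lem}

\begin{proof}
Suppose not. After decreasing $J$, we may assume that $u_J\ne0$. The function
\begin{align*}
(z,\zeta)\longmapsto\sum_{n\ge0}\frac{(-\zeta)^n}{n!}\sum_jh_j'(z)\,I^{n+1}f_j(z)
\end{align*}
is holomorphic on $\Omega\times\C$ and equals $-\db D$ on $\{\zeta=\bar z\}$. So it vanishes identically. Put $t:=1/w$, whose derivative has no zeros in $\Omega$. We have shown the case $p=1$ of
\begin{align}\label{eq:relation}
\sum_j\Big(\frac{\ud^p}{\ud t^p}\,t^j\Big)\,I^nf_j=0\qquad\text{for all }n\ge p .
\end{align}
Assume~\eqref{eq:relation} for some $p$, and differentiate it in $z$ for $n\ge p+1$. The terms in which the derivative falls on $I^nf_j$ sum to zero, by~\eqref{eq:relation} with $n-1$ in place of $n$. The remaining terms give~\eqref{eq:relation} for $p+1$. For $p=n=J$, we obtain $I^Jf_J=0$. Thus $f_J=0$ and $u_J=0$, a contradiction.
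\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The map $(u_1,\ldots,u_J)\mapsto v$ in~\eqref{eq:test} is linear on $V_1\oplus\cdots\oplus V_J$. By Proposition~\ref{prop:energy} and Lemma~\ref{lem:strict}, we have $Q(v)<0$ unless all $u_j$ vanish. So the map is injective, and the min-max principle gives
\begin{align*}
\sum_{j=1}^J\dim V_j\le N(\mu)\qquad\text{for every }J .
\end{align*}
In particular, $V_j=\{0\}$ for large $j$. By~\eqref{eq:codim}, the dimension of $V_j$ then drops from $m$ to $0$ in $m$ steps of size one, at indices $n_1<\cdots<n_m$. These are the orders of the non-zero eigenfunctions. Finally, $\sum_{j\ge1}\dim V_j=n_1+\cdots+n_m$ and $n_i\ge i-1$.
\end{proof}

\section{Domains with maximal multiplicity}\label{sec:sharp}

\subsection{Point charges on a line}

Let $x_1,\ldots,x_n$ be distinct real numbers and $d\in\R^n$. We consider the symmetric matrix
\begin{align*}
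\mathcal M(x,d):=\begin{pmatrix}K&\one\\ \one^{\top}&0\end{pmatrix},\qquad
K_{ii}:=d_i,\qquad K_{ij}:=-\log|x_i-x_j|\quad(i\ne j),
\end{align*}
where $\one$ is the vector of ones. We identify a vector $(c_1,\ldots,c_n,c_0)\in\R^{n+1}$ with the function
\begin{align}\label{eq:potential}
\varphi(w)=c_0-\sum_{i=1}^nc_i\log|w-x_i| .
\end{align}
The kernel $W$ of $\mathcal M(x,d)$ is then given by
\begin{align}\label{eq:kernel}
\sum_{i=1}^nc_i=0,\qquad c_0-\sum_{j\ne i}c_j\log|x_i-x_j|+d_ic_i=0\quad(1\le i\le n).
\end{align}

\begin{df}
We call $(x,d)$ an \emph{$m$-configuration} if $n=m(m+1)/2$, $\dim W=m$, and $c_1^2,\ldots,c_n^2$ form a basis of the space of quadratic forms on $W$.
\end{df}

\begin{prop}\label{prop:config}
An $m$-configuration exists for every $m\ge2$.
\end{prop}

We argue by induction, adding a small cluster of $m+1$ points at each step. The next lemma fixes the shape of the cluster. For $\eta_0<\cdots<\eta_m$, let $\gamma^0\in\R^{m+1}$ be the vector with $\gamma^0_0=1$ and $\sum_j\gamma_j^0\eta_j^p=0$ for $0\le p<m$. Its entries are proportional to $\prod_{i\ne j}(\eta_j-\eta_i)^{-1}$, so none of them vanishes. Let $T^0$ be the symmetric matrix with off-diagonal entries $-\log|\eta_i-\eta_j|$ whose diagonal is determined by $T^0\gamma^0=0$.

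\begin{lem}\label{lem:cluster}
The points $\eta_j$ can be chosen so that the quadratic form of $T^0$ is non-degenerate on $Z:=\{\xi\in\R^{m+1}\;|\;\xi_0=0,\ \one^\top\xi=0\}$.
\end{lem}

\begin{proof}
Since $T^0\gamma^0=0$, we have
\begin{align*}
\xi^\top T^0\xi=-\sum_{i<j}T^0_{ij}\,\gamma_i^0\gamma_j^0\Big(\frac{\xi_i}{\gamma_i^0}-\frac{\xi_j}{\gamma_j^0}\Big)^2 .
\end{align*}
The determinant of this form on $Z$ is a polynomial in the entries $T^0_{ij}$, $i<j$, with coefficients rational in $\eta$. It is not the zero polynomial, since the values $T_{ij}^0=-1/(\gamma_i^0\gamma_j^0)$ make the form positive definite on $Z$. The functions $\log(\eta_j-\eta_i)$ are algebraically independent over $\C(\eta)$, because analytic continuation shifts them by arbitrary independent multiples of $2\pi\ii$. Hence the determinant does not vanish for all $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:config}]
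For $m=2$, take any three points, solve $\alpha_i+\alpha_j=K_{ij}$ for $i\ne j$, and set $d_i=2\alpha_i$. Then $W$ is given by $c_1+c_2+c_3=0$ and $c_0=-\sum_i\alpha_ic_i$. This is a $2$-configuration.

Now let $(x,d^0)$ be an $m$-configuration with kernel $W$. The functions in a basis of $W$ are linearly independent and analytic on $(\max_ix_i,\infty)$, so their Wronskian is non-zero at some point there. After a translation, this point is $0$. We add the points $y_j:=\varepsilon\eta_j$, $0\le j\le m$, with $\eta$ from Lemma~\ref{lem:cluster} and $\varepsilon>0$ small. We let $d$ vary in a small fixed complex neighborhood of $d^0$, and all estimates below are uniform in $d$.

\medskip\noindent\textbf{Reduction.}
Decompose $\R^{n+1}=W\oplus W^\perp$. The block of $\mathcal M(x,d)$ on $W^\perp$ is invertible. Eliminating it from the matrix of the enlarged configuration leaves a Schur complement of size $2m+1$ with the same nullity,
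\begin{align*}
\mathcal N=\begin{pmatrix}S&B\\ B^\top&T\end{pmatrix}.
\end{align*}
Its blocks have the following form.
\begin{itemize}
\item $S=S(d)$ is a quadratic form on $W$, analytic in $d$, with $S(d^0)=0$. Its differential at $d^0$ is $\dot d\mapsto\sum_i\dot d_i\,c_i^2$, which is invertible by hypothesis.
\item The $j$-th column of $B$ is $\Phi(d,y_j)$, where $\Phi$ is analytic, and $\Phi(d^0,y)$ is the functional on $W$ given by evaluation at $y$.
\item $T_{ij}=-\log|y_i-y_j|-g(d,y_i,y_j)$ for $i\ne j$, where $g$ is analytic. The $m+1$ new parameters allow us to choose the diagonal of $T$ freely.
\end{itemize}
Let $\hat B$ and $\hat T$ be the $m\times m$ matrices obtained by deleting the index $j=0$.

By the choice of the origin, the functionals $\partial_y^p\Phi(d,0)/p!$, $0\le p<m$, form a basis. In this basis, the $p$-th row of $B$ is $\varepsilon^p\big(\eta_j^p+O(\varepsilon)\big)_j$. Hence $\hat B$ is invertible, and the kernel of $B$ is spanned by a vector $\gamma=\gamma^0+O(\varepsilon)$ with $\gamma_0=1$. Whenever $\hat B$ and $\hat T$ are invertible, the matrix $\mathcal N$ has rank $m$, that is, nullity $m+1$, if and only if
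\begin{align}\label{eq:system}
T\gamma=0\qquad\text{and}\qquad S-\hat B\,\hat T^{-1}\hat B^\top=0 .
\end{align}

\medskip\noindent\textbf{Solution of~\eqref{eq:system}.}
Since no entry of $\gamma$ vanishes, the first equation determines the diagonal of $T$ as an analytic function of $d$. Write
\begin{align*}
T=L\,\one\one^\top+T',\qquad L:=\log(1/\varepsilon)-g(d,0,0).
\end{align*}
The off-diagonal entries of $T'$ tend to those of $T^0$. Moreover, $T'\gamma=-L(\one^\top\gamma)\one\to0$, since $\one^\top\gamma=O(\varepsilon)$. Thus $T'\to T^0$ as $\varepsilon\to0$. Decomposing $\R^m=\R\one\oplus Z$ and using Lemma~\ref{lem:cluster}, we see that $\hat T$ is invertible, with
\begin{align*}
\hat T^{-1}=O(1),\qquad\hat T^{-1}\one=O(1/|L|).
\end{align*}
As $\hat B=\Phi(d,0)\one^\top+O(\varepsilon)$, it follows that $R_\varepsilon(d):=\hat B\hat T^{-1}\hat B^\top$ tends to zero. By Cauchy's estimates, so does its derivative in $d$. For small $\varepsilon$, the equation $S(d)-R_\varepsilon(d)=0$ therefore has a real solution near $d^0$, at which its differential is invertible. At this solution, the enlarged matrix has nullity $m+1$.

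\medskip\noindent\textbf{The basis property.}
The left-hand sides of~\eqref{eq:system} define a smooth map $\Xi$ on all symmetric matrices near the enlarged matrix. It vanishes on the manifold of matrices of nullity $m+1$. By the previous step, $\ud\Xi$ is injective on variations of the $n+m+1$ diagonal parameters. If $\sum_i\dot d_i\,c_i^2$ vanishes on the new kernel, then the diagonal variation $\dot d$ is tangent to this manifold, and so $\dot d=0$. Thus the $n+m+1=(m+1)(m+2)/2$ forms $c_i^2$ are linearly independent on the new kernel, and they form a basis.
\end{proof}

\subsection{From point charges to polygons}

Fix an $m$-configuration $(x,d)$ with kernel $W$. Note that $n\ge3$.

\begin{lem}\label{lem:SC}
There is a conformal map from $\HH$ onto a plane domain $\Pi_\infty$ that is bounded by $n$ disjoint broken lines and has $n$ ends. These ends are half-strips, and they correspond to $x_1,\ldots,x_n$.
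\end{lem}

\begin{proof}
Map $\HH$ onto $\D$, let $\xi_i$ be the images of the $x_i$, and choose points $\sigma_i\in\partial\D$ that interlace with them. Consider the Schwarz--Christoffel map with derivative
\begin{align*}
\prod_{i=1}^n(1-\bar\sigma_i\zeta)^{-2/n}\cdot\prod_{i=1}^n\frac{1-\bar\sigma_i\zeta}{1-\bar\xi_i\zeta}.
\end{align*}
The first product is the derivative of a conformal map onto a convex $n$-gon. By interlacing, the argument of the second product takes only two values on $\partial\D$, which differ by $\pi$. So this product maps $\D$ into a half-plane bounded by a line through $0$. The map is thus close-to-convex, and injective by Kaplan's theorem~\cite{Kap52}.

Each simple pole $\xi_i$ gives a half-strip of positive width. Each arc between consecutive poles is sent onto two half-lines that meet with interior angle $2\pi(1-1/n)>\pi$. By injectivity, such a vertex cannot coincide with another boundary point. Two half-lines meeting elsewhere would have to be collinear, and then one of them would contain the vertex of the other. So the broken lines are disjoint.
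\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $w\in\HH$ be the conformal coordinate on $\Pi_\infty$ given by Lemma~\ref{lem:SC}. In the $i$-th end, of width $b_i$, let $y$ be the outward longitudinal coordinate. Then
\begin{align}\label{eq:end}
-\log|w-x_i|=\frac{\pi y}{b_i}+\ell_i+o(1),\qquad y\to\infty .
\end{align}
We place the cross-cut $\Gamma_i=\{y=0\}$ far enough out that $\{y\ge0\}$ is a straight half-strip and $\ell_i>d_i$. Let $\Pi$ be the bounded polygon cut off by the $\Gamma_i$, and set
\begin{align*}
\alpha_i^0:=\pi/(\ell_i-d_i)>0 .
\end{align*}
For $\alpha$ near $\alpha^0$ and small $s>0$, we define $L_i\in(0,\pi/(2s))$ by $b_is\tan(sL_i)=\alpha_i$. Let $\Omega_{s,\alpha}$ be the simple polygon obtained from $\Pi_\infty$ by truncating the $i$-th end at $y=L_i$.

\medskip\noindent\textbf{Reduction to the core.}
Consider the Neumann form $Q_{s^2}$ on $\Omega_{s,\alpha}$. Since $sL_i<\pi/2$, it is coercive on the functions that vanish on $\Pi$. We minimize it over all extensions of a given $f\in W^{1,2}(\Pi)$. Separation of variables in the arms gives the form
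\begin{align*}
\mathfrak q_{s,\alpha}(f)=\int_\Pi\big(|\nabla f|^2-s^2f^2\big)\,\ud A-\sum_i\alpha_i\langle f\rangle_i^2+\sum_i\sum_{p\ge1}\theta_{ip}\tanh(\theta_{ip}L_i)\,f_{ip}^2 .
\end{align*}
Here $\langle f\rangle_i$ is the mean of $f$ on $\Gamma_i$, the $f_{ip}$ are its higher orthonormal cosine coefficients there, and $\theta_{ip}:=((\pi p/b_i)^2-s^2)^{1/2}$. The forms $Q_{s^2}$ and $\mathfrak q_{s,\alpha}$ have the same nullity and the same negative index.

As $s\to0$, we have $L_i\to\infty$. Hence $\mathfrak q_{s,\alpha}$ extends to $s=0$, continuously in $(s,\alpha)$ for the norm of bounded forms on $W^{1,2}(\Pi)$. In $\mathfrak q_{0,\alpha}$, the coefficient of $f_{ip}^2$ is $\pi p/b_i$.

\medskip\noindent\textbf{The limiting kernel.}
A function $f$ lies in the kernel of $\mathfrak q_{0,\alpha}$ if and only if it extends to a harmonic function on $\Pi_\infty$ that satisfies the Neumann condition and equals $\langle f\rangle_i(1+\alpha_iy/b_i)+o(1)$ in the $i$-th end. By reflection in the coordinate $w$, such a function has the form~\eqref{eq:potential} with $\sum_{i\ge1}c_i=0$. In view of~\eqref{eq:end}, the conditions in the ends read
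\begin{align*}
\pi c_i=\alpha_i\langle f\rangle_i,\qquad\langle f\rangle_i=c_i\ell_i+c_0-\sum_{j\ne i}c_j\log|x_i-x_j| .
\end{align*}
For $\alpha=\alpha^0$, eliminating $\langle f\rangle_i$ gives exactly~\eqref{eq:kernel}. So the kernel of $\mathfrak q_{0,\alpha^0}$ is identified with $W$, and on it $\langle f\rangle_i=\pi c_i/\alpha_i^0$.

\medskip\noindent\textbf{Persistence of the kernel.}
The form $\mathfrak q_{0,\alpha^0}$ is coercive up to a compact form, so it is invertible on the orthogonal complement of $W$. For $(s,\alpha)$ near $(0,\alpha^0)$, the Schur complement $\Sigma_s(\alpha)$ of $\mathfrak q_{s,\alpha}$ on $W$ is therefore defined and continuous. The map $\Sigma_0$ is smooth and vanishes at $\alpha^0$. Its differential there is
\begin{align*}
\dot\alpha\longmapsto-\sum_i\dot\alpha_i\,(\pi/\alpha_i^0)^2\,c_i^2 ,
\end{align*}
which is invertible because $(x,d)$ is an $m$-configuration. By homotopy invariance of the Brouwer degree, for every small $s>0$ there is $\alpha$ near $\alpha^0$ with $\Sigma_s(\alpha)=0$. Then $s^2$ is a Neumann eigenvalue of $\Omega_{s,\alpha}$ of multiplicity $m$.

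Finally, by Poincar\'e's inequality, $\mathfrak q_{0,\alpha}$ is coercive on the subspace $\{\langle f\rangle_1=\cdots=\langle f\rangle_n=0\}$, which has codimension $n$. The same holds for $\mathfrak q_{s,\alpha}$ when $s$ is small. Hence $N(s^2)+m\le n$, that is, $N(s^2)\le m(m-1)/2$. Theorem~\ref{thm:upper} gives the opposite inequality.
\end{proof}

\appendix

\section{Expansion at a boundary point}\label{app}

We prove Lemma~\ref{lem:order}. Write $f=f_u$, and let primes denote derivatives in $w$. Let $M_f(\rho)$ be the supremum of $|f|$ on $\overline\HH\cap\{|w|\le\rho\}$. For real $x$ with $|x|<1$, we apply~\eqref{eq:factorial} along the boundary arc that corresponds to $[0,x]$. With~\eqref{eq:derivatives}, this gives $|u|+|\nabla r|\le CM_f(|x|)$ at the point $z(x)$. So~\eqref{eq:bc} implies
\begin{align}\label{eq:imag}
|\Im f'(x)|\le C\,M_f(|x|)\,|z'(x)|\qquad\text{for almost every }x\in(-1,1).
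\end{align}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
\textbf{The expansion.}
Since $f=O(|w|^j)$, the function $x^{-j}\Im f'(x)$ lies in $L^q(-1,1)$ by~\eqref{eq:imag}. Choose $g\in H^q(\HH)$ with this imaginary part on $(-1,1)$. The function $f'-w^jg$ converges in $L^q(-1,1)$ to real boundary values. By reflection, it is holomorphic near $0$, with real Taylor coefficients. Hence $f'$ is a real polynomial of degree less than $j$, plus $w^j(g+\tilde g)$ with $\tilde g$ holomorphic near $0$.

We integrate along $[0,w]$, using~\eqref{eq:carleson} and $f(0)\in\R$. This shows that $f$ is a real polynomial of degree at most $j$, plus $O(|w|^{j+\delta})$. As $f=O(|w|^j)$, the polynomial equals $c\,w^j$. Both estimates follow.

\medskip\noindent\textbf{The case $c=0$.}
We know that $f=O(|w|^{j+\delta})$. It suffices to prove the following claim and apply it finitely many times: if $f=O(|w|^\nu)$ with $j<\nu<j+1$, and $\nu'\in(\nu+\delta/2,\nu+\delta)$ is not an integer, then $f=O(|w|^{\min(\nu',j+1)})$.

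By~\eqref{eq:imag} and~\eqref{eq:carleson}, the function $b:=\Im f$ on $\R$ satisfies $b(0)=0$ and
\begin{align*}
|b(x)-b(y)|\le C\rho^\nu|x-y|^\delta\qquad\text{for }|x|,|y|\le\rho<1 .
\end{align*}
Using a smooth dyadic partition of unity, write $b=\sum_{i\ge2}b_i$ near $0$, with $b_i$ supported in $\{2^{-i-1}\le|x|\le2^{-i+1}\}$. Let
\begin{align*}
F_i(w):=\frac1\pi\int_\R\frac{b_i(x)}{x-w}\,\ud x .
\end{align*}
By the H\"older bound and scaling, $F_i$ is continuous on $\overline\HH$, has imaginary part $b_i$ on $\R$, and satisfies $|F_i|\le C2^{-i\nu'}$. It extends by reflection to $\{|w|<2^{-i-1}\}$, with the same bound. Let $P_i$ be its Taylor polynomial of degree $\lfloor\nu'\rfloor$ at $0$, which is real. Cauchy's estimates give
\begin{align*}
|F_i(w)-P_i(w)|\le C\,2^{-i\nu'}\min\Big\{(2^i|w|)^{\lfloor\nu'\rfloor},\ (2^i|w|)^{\lfloor\nu'\rfloor+1}\Big\},\qquad w\in\overline\HH .
\end{align*}
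Since $\nu'$ is not an integer, $F:=\sum_i(F_i-P_i)$ converges uniformly on bounded subsets of $\overline\HH$, and $F=O(|w|^{\nu'})$. The function $f-F$ is continuous and real on $\R$ near $0$, so it is holomorphic near $0$. It is $O(|w|^\nu)$, and hence $O(|w|^{j+1})$. This proves the claim.
\end{proof}

\end{document}
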